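\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Excursion splicing and its application to the\\
continuity problem for local times}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a necessary and sufficient condition for the joint continuity of the
local times of a Markov process, assuming neither symmetry, duality nor
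recurrence. If $u$ denotes the $1$-potential kernel of the local times, the
condition is that the Gaussian process with covariance $u(x,y)u(y,x)$ be
continuous. The proof replaces isomorphism theorems by cutting and splicing
excursions. We also characterize the continuity of the associated permanental
processes and the boundedness of local times.
\end{abstract}

\section{Introduction}

The \emph{continuity problem} for the local times $\{l^x_t\}$ of a Markov
process $X$ asks exactly when $(t,x)\mapsto l^x_t$ can be chosen continuous.
One looks for an answer in terms of the kernel
\begin{align}\label{101}
u(x,y)=\bE_x\left(\int_0^\infty e^{-t}\,dl^y_t\right),
\end{align}
which is the $1$-potential density when the local times are occupation
densities. Trotter \cite{Tro} proved continuity for Brownian motion. Boylan
\cite{Boy} and Getoor and Kesten \cite{GK} found general sufficient
conditions, and the latter authors showed that continuity can fail. For
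L\'evy processes the problem was solved by Barlow and Hawkes \cite{BH} and
Barlow \cite{Bar}.

Marcus and Rosen \cite{MR92} solved it for strongly symmetric processes. In
that case $u$ is a covariance, and they deduced from Dynkin's isomorphism
theorem that
\begin{align}\label{102}
\text{$l$ is jointly continuous}\iff
\begin{array}{l}\text{the Gaussian process with covariance}\\
\text{$u(x,y)$ is continuous.}\end{array}
\end{align}
Without symmetry, Eisenbaum and Kaspi \cite{EK07} proved that a majorizing
measure condition is sufficient, and they recorded the general problem as
open. Marcus and Rosen \cite{MR13} obtained another sufficient condition
through permanental processes. In the opposite direction, they proved in
\cite{MR17} a Sudakov type inequality which shows that certain permanental
processes are unbounded. We know of no condition that has been proved both
necessary and sufficient for general Markov processes.

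The purpose of this paper is to supply one. For every Borel right process,
and on every set of points that are regular for themselves, we prove that
\begin{align}\label{103}
\text{$l$ is jointly continuous}\iff
\begin{array}{l}\text{the Gaussian process with covariance}\\
\text{$u(x,y)u(y,x)$ is continuous.}\end{array}
\end{align}
See Theorem \ref{main} and Corollary \ref{maincor}. The implication
``$\Leftarrow$'' is close to the results of \cite{EK07} and \cite{MR13}. The
main new result is ``$\Rightarrow$''.

It is natural to try to imitate the proof of \eqref{102}. An isomorphism
theorem does exist without symmetry \cite{EK09}, but it leads to a permanental
process. The Gaussian comparison and concentration inequalities, on which
lower bounds for suprema usually rest, are then no longer at hand.

We turn instead to an excursion decomposition, which resembles one used by
Noba and Yano \cite{NY}. They built a refracted
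L\'evy process by cutting excursions at a passage time and splicing other
paths onto them. They then solved its exit problem by separating the first
excursion that leaves an interval from the excursions before it. We cut the
path at the passage times between the points of a finite set $F$. We keep
the excursions that cross from one point of $F$ to another, and between two
crossings we splice in a fresh string of returning excursions. The law of the
process does not change. Hence, at an independent exponential time $\be$ and
given the crossings, the variables
\begin{align}\label{104}
l^x_{\be},\quad x\in F,\qquad\text{are independent and gamma distributed.}
\end{align}
The independence behind \eqref{104} goes back to It\^o \cite{Ito}, and the
analogous representation of permanental vectors is the basis of \cite{MR17}.

We add two ingredients. The first says that, if the points of $F$ are well
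separated, then at least half of the variables \eqref{104} have large
fluctuations, however asymmetric $X$ may be (Lemma \ref{foster}). The second
is an induction which adds up these fluctuations over all scales and needs no
concentration inequality for suprema (Theorem \ref{lower}). Following large
local times through nested sets is in the spirit of \cite{Bar}. The nested
sets come from Talagrand's partitioning theorem.

The same estimates decide when the associated permanental processes are
continuous. They also give the size of the discontinuity of the local times at
a given point up to universal constants, and hence a criterion for
boundedness.

The paper proceeds as follows. Section 2 fixes notation and collects known
tools. Section 3 contains the calculations on excursions. Section 4 recalls
the two classical criteria. Section 5 proves the lower bound. Sections 6 and 7
treat the continuity of local times and of permanental processes,
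respectively, and Section 8 treats boundedness. Appendix \ref{app} contains a
standard chaining argument.

\section{Notation and preliminaries}

Let $X=\{X_t:t\ge0\}$ be a Borel right process on a Lusin metric space $E$,
with cemetery $\partial$ and laws $\bP_z$, $z\in E$. Put
$T_x=\inf\{t>0:X_t=x\}$. We fix a non-empty set $K\subset E$ such that
$\bP_x(T_x=0)=1$ for all $x\in K$. For $x,y\in K$ we set
\begin{align}
\psi(x,y)=\bE_x\left(e^{-T_y}\right),\qquad
d(x,y)=\sqrt{1-\psi(x,y)\psi(y,x)}.
\end{align}
We have $\psi(x,x)=1$, and $\psi(x,y)<1$ for $x\ne y$ by right-continuity of
paths. The strong Markov property gives $\psi(x,z)\ge\psi(x,y)\psi(y,z)$.
Hence $d^2$ is a metric on $K$, and so is $d$. Diameters always refer to $d$.
Topological notions, and the open balls $B(x,\epsilon)\subset K$, refer to the
original metric of $E$.

Each $x\in K$ has a local time $L^x$, unique up to a constant factor (see
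\cite[Section V.3]{BG} and \cite[Chapter 3]{MRbook}). It is a continuous
additive functional, the measure $dL^x_t$ is carried by $\{t:X_t=x\}$, and
$\bP_x$-a.s.\ we have $L^x_t>0$ for all $t>0$. We normalize it by
\begin{align}\label{202}
\bE_z\left(\int_0^\infty e^{-t}\,dL^x_t\right)=\bE_z\left(e^{-T_x}\right).
\end{align}
Every other choice of local times has the form $l^x=c(x)L^x$ with
$c:K\to(0,\infty)$, and then $u(x,y)=\psi(x,y)c(y)$. A \emph{jointly continuous
version} of $l$ is a family $\widetilde l$ such that, under every $\bP_z$, we
have $\widetilde l^x=l^x$ a.s.\ for each $x\in K$, and
$(t,x)\mapsto\widetilde l^x_t$ is a.s.\ continuous on $[0,\infty)\times K$.

Let $\be$ be an exponential variable of mean one, independent of $X$. We write
$\widehat X$ for $X$ sent to $\partial$ at time $\be$, with
$\widehat X_\infty=\partial$, and we put $\widehat L^x_t=L^x_{t\wedge\be}$.

\begin{Def}
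For a finite non-empty $F\subset K$, let
\begin{align}\label{203}
\gamma_2(F)=\min\,\max_{x\in F}\sum_{n\ge0}2^{n/2}\diam A_n(x).
\end{align}
The minimum is over all refining sequences of partitions $\mathcal A_n$ of $F$
with $\mathcal A_0=\{F\}$ and $|\mathcal A_n|\le2^{2^n}$, and $A_n(x)$ is the
cell of $\mathcal A_n$ containing $x$. For $U\subset K$ and $x\in K$, let
\begin{align}
\gamma_2(U)=\sup\{\gamma_2(F):F\subset U\text{ finite}\},\qquad
\gamma(x)=\lim_{\epsilon\downarrow0}\gamma_2(B(x,\epsilon))\in[0,\infty].
\end{align}
\end{Def}

In \eqref{203} one may use singletons as soon as the bound on
$|\mathcal A_n|$ permits, so only finitely many sequences matter. Thus
$\gamma_2(F)$ depends continuously on the distances in $F$. It increases with
$F$, and $\gamma_2(F)\ge\diam F$. In particular, for each $x\in K$ we can
choose finite sets $F_n$ such that
\begin{align}\label{205}
x\in F_n\subset B(x,1/n),\qquad \gamma_2(F_n)\to\gamma(x).
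\end{align}

We use two theorems of Talagrand. Part $(i)$ below is the majorizing measure
theorem (\cite{Tal87}, \cite[Theorem 2.4.1]{Tal}). Part $(ii)$ is a special
case of the partitioning theorem \cite[Theorem 2.3.16]{Tal}, and it involves
no probability.

\begin{Thm}[\cite{Tal}]\label{tal}
There is a universal constant $C$ such that the following hold for every
finite metric space $(F,d)$.

$(i)$ If $G$ is a centered Gaussian process on $F$ with
$\bE((G_x-G_y)^2)=d(x,y)^2$, then $\gamma_2(F)\le C\,\bE(\max_FG)$.

$(ii)$ Let $r\ge4$ be an integer, let $c>0$, and let $V$ be a non-negative
non-decreasing function of the non-empty subsets of $F$. Suppose that
\begin{align}
V(H_1\cup\dots\cup H_m)\ge ca\sqrt{\log m}+\min_iV(H_i)
\end{align}
whenever $a>0$, $m\ge2$, the points $t_1,\dots,t_m\in F$ have mutual distances
at least $a$, and $\emptyset\ne H_i\subset\{x:d(x,t_i)\le a/r\}$. Then
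$\gamma_2(F)\le Cr\,(V(F)/c+\diam F)$.
\end{Thm}

For $\nu>0$ let $\Gamma_\nu$ be a gamma variable of shape $\nu$ and rate one,
and let $\Gamma_0=0$.

\begin{Lem}\label{gamma}
Let $s\ge1$. Then
\begin{align}
\bP\left(|\sqrt{\Gamma_\nu}-\sqrt\nu|>s\right)&\le2e^{-s^2},&&\nu\ge0,
\label{207}\\
\bP\left(\sqrt{\Gamma_\nu}\ge\sqrt\nu+s\right)&\ge e^{-11s^2},&&\nu\ge1.
\label{208}
\end{align}
If $S$ is a random walk from $0$ with exponential steps of mean one, then
\begin{align}\label{209}
\bP\left(\max_{j\le n}|S_j-j|>2s\sqrt n+s^2\right)\le2e^{-s^2},\qquad n\ge0.
\end{align}
\end{Lem}

\begin{proof}
Let $\nu>0$. Chernoff's bound for $\bP(\Gamma_\nu\ge\nu z)$, $z>1$, and for
$\bP(\Gamma_\nu\le\nu z)$, $0<z<1$, is $e^{-\nu(z-1-\log z)}$. Since
$z-1-\log z\ge(\sqrt z-1)^2$, we get \eqref{207}.

By Doob's inequality, Chernoff's bound for $S_n-n$ also applies to
$\max_{j\le n}(S_j-j)$. It applies to $\max_{j\le n}(j-S_j)$ too, because
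$\bE(e^{-\lambda(S_n-n)})\le\bE(e^{\lambda(S_n-n)})$ for $0<\lambda<1$. Taking
$nz=(\sqrt n+s)^2$ gives \eqref{209}.

Let $\nu\ge1$. The density of $\sqrt{\Gamma_\nu}$ is
$f(z)=2z^{2\nu-1}e^{-z^2}/\Gamma(\nu)$, and $f(\sqrt\nu)\ge1/2$ by Stirling's
formula. From $\log(1+v)\ge v-v^2/2$ we obtain
$f(\sqrt\nu+t)\ge\frac12e^{-t-2t^2}$ for $t\ge0$. For $t\in[s,s+1]$ this is at
least $\frac12e^{-10s^2}\ge e^{-11s^2}$, which proves \eqref{208}.
\end{proof}

\section{Calculations on excursions away from a finite set}

Let $F\subset K$ be finite and non-empty, and let
$\psi_F=(\psi(x,y))_{x,y\in F}$. We cut the path of $\widehat X$ at the times
\begin{align}
\sigma_0=\inf\{t\ge0:\widehat X_t\in F\},\qquad
\sigma_{k+1}=\inf\{t>\sigma_k:\widehat X_t\in F\setminus\{\xi_k\}\},
\end{align}
where $\xi_k=\widehat X_{\sigma_k}\in F\cup\{\partial\}$. If $\xi_k=x\in F$, we
call $[\sigma_k,\sigma_{k+1})$ a \emph{stay} at $x$, and we call
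$\Lambda_k=\widehat L^x_{\sigma_{k+1}}-\widehat L^x_{\sigma_k}$ its
\emph{gain}. Let $N_x$ be the number of stays at $x$.

\begin{Thm}\label{splice}
There are numbers $q_x=q^F_x\in(0,\infty)$, $x\in F$, and a substochastic
matrix $P$ on $F$ with zero diagonal and spectral radius less than one, which
have the following properties.

$(i)$ Under every $\bP_z$, the sequence $\xi$ is a Markov chain with matrix
$P$, absorbed at $\partial$. Given $\xi$, the gains are independent
exponential variables of rates $q_{\xi_k}$. Consequently, given $\xi$, the
variables $q_xL^x_\be$, $x\in F$, are independent and have the laws of
$\Gamma_{N_x}$.

$(ii)$ The matrix $A=\diag(q)(I-P)$ is the inverse of $\psi_F$.

$(iii)$ For distinct $x,y\in F$ we have
\begin{align}\label{302}
q^F_x\ge q^{\{x,y\}}_x=\frac1{d(x,y)^2}.
\end{align}
\end{Thm}

\begin{proof}
\textbf{Step 1.} We consider a single stay, under $\bP_x$ with $x\in F$. Since
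$\sigma_1>0$ and $\bE_x(L^x_\be)=1$, we have $0<\Lambda_0<\infty$ a.s. Let
$\eta(s)=\inf\{t:\widehat L^x_t>s\}$. Then
$\{\Lambda_0>s\}=\{\eta(s)<\sigma_1\}$, and on this event
$\widehat X_{\eta(s)}=x$ and $\widehat L^x_{\eta(s)}=s$. The strong Markov
property at $\eta(s)$ gives
\begin{align}
\bP_x(\Lambda_0>s+t,\ \xi_1=y)
=\bP_x(\Lambda_0>s)\,\bP_x(\Lambda_0>t,\ \xi_1=y)
\end{align}
for $s,t\ge0$ and $y\in F\cup\{\partial\}$. Summing over $y$ shows that
$\Lambda_0$ is exponential, with some rate $q_x\in(0,\infty)$. Taking $t=0$
shows that it is independent of $\xi_1$. We put $P_{xy}=\bP_x(\xi_1=y)$.

\textbf{Step 2.} We join the stays. Step 1 and the strong Markov property at
the times $\sigma_k$ give the asserted law of $\xi$ and of the gains. The
functional $\widehat L^x$ grows only during stays at $x$, so that
\begin{align}\label{304}
L^x_\be=\sum_{k:\,\xi_k=x}\Lambda_k.
\end{align}
These sums are finite and the rates are bounded. Hence $\xi$ is a.s.\
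absorbed, from every starting point, and $P$ has spectral radius less than
one. This proves $(i)$.

\textbf{Step 3.} By \eqref{202} and \eqref{304}, we have
$\psi(x,y)=\bE_x(L^y_\be)=((I-P)^{-1})_{xy}/q_y$, which is $(ii)$. Since
$A_{xx}=q_x$, inverting a $2\times2$ matrix gives the equality in \eqref{302}.
Under $\bP_x$, enlarging $F$ can only decrease $\sigma_1$ and $\Lambda_0$.
This gives the inequality.
\end{proof}

\begin{Rem}
A stay at $x$ consists of a string of excursions that return to $x$ without
meeting $F\setminus\{x\}$, followed by one that crosses or is killed. The
number $q^F_x$ is the mass of the latter kind under the excursion measure,
killing at $x$ included. Step 1 is the decomposition used in
\cite[Lemma 6.1]{NY}, and $(i)$ expresses that the strings can be resampled
while the crossings are kept. If $X$ is a spectrally negative L\'evy process
of unbounded variation, with scale function $W^{(1)}$ and inverse Laplace
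exponent $\Phi$, then
\begin{align}
d(0,a)^2=e^{-\Phi(1)a}\,W^{(1)}(a)/\Phi'(1),\qquad a>0.
\end{align}
Thus \eqref{302} corresponds to \cite[Theorem 3.1]{NY}, with $d^2$ in the role
of the scale function.
\end{Rem}

Inequality \eqref{302} bounds the rates from below. The next lemma bounds them
from above on average. It is a non-reversible form of Foster's identity for
electrical networks \cite{Fos}. For a related comparison between a chain and
its symmetrization, see Doyle and Steiner \cite{DS}.

\begin{Lem}\label{foster}
Suppose that $F$ consists of $m\ge2$ points with mutual distances at least
$a>0$, and that $(\diam F)^2\le1/2$. Then
\begin{align}
\sum_{x\in F}q^F_x\le\frac{5m}{a^2}.
\end{align}
\end{Lem}

\begin{proof}
Fix $o\in F$ and put $w_y=\psi(o,y)\in[1/2,1]$. Let $M=\diag(w)A$ and
$g=M^{-1}$, so that $g_{xy}=\psi(x,y)/w_y$. The off-diagonal entries of $M$
are non-positive and its row sums are non-negative. Its column sums are
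$(\psi_FA)_{oy}=1_{\{y=o\}}\ge0$. Hence $M+M^\top$ is diagonally dominant and
positive semidefinite.

\textbf{Step 1.} We show that $\tr(gM^\top)\le m$. Let
$M_\epsilon=M+\epsilon I$ with $\epsilon>0$. For a complex vector $v\ne0$, the
number $\beta=v^*M_\epsilon v$ has positive real part. If
$M_\epsilon^\top v=\lambda M_\epsilon v$, then $\bar\beta=\lambda\beta$, and so
$|\lambda|=1$. Thus all eigenvalues of $M_\epsilon^{-1}M_\epsilon^\top$ have
modulus one, and its trace is at most $m$. Now let $\epsilon\downarrow0$.

\textbf{Step 2.} Put $\Delta_{xy}=g_{xx}+g_{yy}-g_{xy}-g_{yx}$. For $x\ne y$,
\begin{align}
\Delta_{xy}=\frac{1-\psi(y,x)}{w_x}+\frac{1-\psi(x,y)}{w_y}
\ge1-\psi(x,y)\psi(y,x)\ge a^2.
\end{align}
Since $\Delta_{xx}=0$, and since the row and column sums of $M$ are
non-negative, we obtain
\begin{align}
\frac{a^2}2\sum_{x\ne y}|A_{xy}|\le-\sum_{x,y}M_{xy}\Delta_{xy}
\le\tr(gM^\top)+\tr(gM)\le2m.
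\end{align}
Finally, $(A\psi_F)_{xx}=1$ gives $q_x\le1+\sum_{y\ne x}|A_{xy}|$. Therefore
$\sum_xq_x\le m+4m/a^2$, and the claim follows from $a\le1$.
\end{proof}

Two further consequences of Theorem \ref{splice} will be needed. Let
$Y^x=\widehat L^x/\sqrt{L^x_\be}$, with $Y^x=0$ when $L^x_\be=0$. This is a
random element of $C[0,\infty]$, equipped with the supremum norm, and
$\widehat L^x=\|Y^x\|\,Y^x$.

\begin{Lem}\label{uniform}
For $x,y\in K$, $z\in E$ and $s\ge1$, we have
\begin{align}
\bP_z\big(\|Y^x-Y^y\|>14s\,d(x,y)\big)\le8e^{-s^2}.
\end{align}
\end{Lem}

\begin{proof}
Let $x\ne y$, $F=\{x,y\}$ and $d=d(x,y)$. Write $Z_x=\sqrt{L^x_\be}$,
$Z_y=\sqrt{L^y_\be}$, $Z=Z_x\vee Z_y$ and $N=N_x\vee N_y$. By Theorem
\ref{splice}, the total gains of the first $j$ stays at $x$ and at $y$ can be
written as $d^2S_j$ and $d^2S'_j$. Here $S$ and $S'$ are random walks as in
\eqref{209}, defined on an enlarged probability space, and $S$, $S'$ and $\xi$
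are independent. Put $R=\max_{j\le N}(|S_j-j|\vee|S'_j-j|)$.

The stays at $x$ and $y$ alternate. Hence $|N_x-N_y|\le1$, and during the
$j$th stay at either point both $\widehat L^x/d^2$ and $\widehat L^y/d^2$ lie
in $[j-1-R,\,j+R]$. By \eqref{207} and \eqref{209}, outside an event of
probability at most $8e^{-s^2}$ we have
\begin{align}
|Z_x-d\sqrt{N_x}|\le sd,\qquad|Z_y-d\sqrt{N_y}|\le sd,\qquad
R\le2s\sqrt N+s^2.
\end{align}
These imply $|Z_x-Z_y|\le3sd$ and
$\|\widehat L^x-\widehat L^y\|\le d^2(1+2R)\le4sdZ+7s^2d^2$. If $Z\le sd$, then
$\|Y^x-Y^y\|\le Z\le sd$. Otherwise,
\begin{align}
\|Y^x-Y^y\|\le\frac{\|\widehat L^x-\widehat L^y\|}{Z}+|Z_x-Z_y|\le14sd,
\end{align}
as required.
\end{proof}

For $\alpha>0$, a non-negative process $\{\Theta_x:x\in K\}$ is called
\emph{$\alpha$-permanental} with kernel $\psi$ if, for all finite $F$ and all
$\lambda\in[0,\infty)^F$,
\begin{align}\label{perm}
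\bE\left(e^{-\sum_{x\in F}\lambda_x\Theta_x}\right)
=\det(I+\psi_F\diag(\lambda))^{-\alpha}.
\end{align}
The following facts are known (see \cite{EK09} and \cite{MR17}). We include
the short proof.

\begin{Lem}\label{permrep}
The process $\Theta$ exists and has covariance $\alpha\psi(x,y)\psi(y,x)$. For
each finite $F$ there is a random vector $(J_x)_{x\in F}$ of non-negative
integers such that $(q^F_x\Theta_x)_{x\in F}$ has the law of a vector of
conditionally independent gamma variables of shapes $\alpha+J_x$ and rate one.
If $F=\{x,y\}$, then $J_x=J_y$.
\end{Lem}

\begin{proof}
Put $z_x=q_x/(q_x+\lambda_x)$. By $(ii)$ of Theorem \ref{splice}, the
right-hand side of \eqref{perm} equals
\begin{align}
\Big(\prod_{x\in F}z_x^\alpha\Big)\cdot\det(I-P)^\alpha
\exp\Big(\alpha\sum_{n\ge1}\frac1n\tr\big((\diag(z)P)^n\big)\Big).
\end{align}
The expression after the dot is a power series in $z$ with non-negative
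coefficients, and it equals one at $z=(1,\dots,1)$. It is therefore the
generating function of a random vector $J$. For $F=\{x,y\}$ it depends only on
$z_xz_y$, so that $J_x=J_y$. As $z_x^\nu$ is the Laplace transform of
$\Gamma_\nu/q_x$, the representation follows. The laws \eqref{perm} are
consistent, so $\Theta$ exists. Expanding the logarithm of \eqref{perm} to
second order gives the covariance.
\end{proof}

In particular, there is a centered Gaussian process $\{G_x:x\in K\}$ with
\begin{align}\label{gauss}
\bE(G_xG_y)=\psi(x,y)\psi(y,x),\qquad\bE\big((G_x-G_y)^2\big)=2d(x,y)^2.
\end{align}

\section{The criteria of Barlow--Hawkes and Marcus--Rosen}

For comparison we recall the two cases in which the problem has been solved.
Neither result is used in our proofs.

\begin{Thm}[\cite{BH}, \cite{Bar}]\label{BHthm}
Let $X$ be a real L\'evy process with characteristic exponent $\Psi$. Suppose
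that $X$ is not compound Poisson and that $0$ is regular for itself. Let
$\bar\varphi$ be the non-decreasing rearrangement on $[0,1]$ of
\begin{align}
\varphi(x)=\left(\int_\bR(1-\cos\lambda x)\,
\mathrm{Re}\,\frac1{1+\Psi(\lambda)}\,d\lambda\right)^{1/2}.
\end{align}
Then the occupation densities of $X$ have a jointly continuous version if and
only if $\int_{0+}\bar\varphi(v)\,v^{-1}(\log(1/v))^{-1/2}\,dv<\infty$.
\end{Thm}

\begin{Thm}[\cite{MR92}]\label{MRthm}
Let $X$ be a strongly symmetric standard process on a locally compact
separable metric space, with finite $1$-potential density $u$. Then
\eqref{102} holds.
\end{Thm}

In Theorem \ref{BHthm}, $\varphi(x-y)$ is comparable to $d(x,y)$. In Theorem
\ref{MRthm}, let $\varrho=u(x,y)/\sqrt{u(x,x)u(y,y)}$ be the correlation of
the Gaussian process. Then $d^2=1-\varrho^2$ lies between $1-\varrho$ and
$2(1-\varrho)$. Both criteria are thus governed by the metric $d$.

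\section{Lower bound for the maximum}

We isolate the structure that local times and permanental processes share.

\begin{Def}\label{field}
A family $\{Z_x:x\in K\}$ of non-negative random variables is a \emph{gamma
field} if, for each finite $F\subset K$, there is a random vector
$(N_x)_{x\in F}$, possibly on an enlarged probability space, such that:

$(a)$ given $N$, the variables $q^F_xZ_x^2$, $x\in F$, are independent and
have the laws of $\Gamma_{N_x}$;

$(b)$ $|N_x-N_y|\le1$ if $F=\{x,y\}$;

$(c)$ $N_x\in\{0\}\cup[1,\infty)$ for all $x\in F$.
\end{Def}

By Theorem \ref{splice}, $\{\sqrt{L^x_\be}\}$ is a gamma field under every
$\bP_z$. By Lemma \ref{permrep}, $\{\sqrt{\Theta_x}\}$ satisfies $(a)$ and
$(b)$ for all $\alpha>0$, and it is a gamma field for $\alpha\ge1$. Properties
$(a)$ and $(b)$, together with \eqref{302} and \eqref{207}, give
\begin{align}\label{501}
\bP\big(|Z_x-Z_y|>3s\,d(x,y)\big)\le4e^{-s^2},\qquad s\ge1.
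\end{align}

The following theorem is the main estimate of this paper.

\begin{Thm}\label{lower}
There is a universal constant $c_0>0$ with the following property. Let $Z$ be
a gamma field, and let $H\subset K$ be a finite set whose diameter $\delta$
satisfies $\delta^2\le1/2$. Then, for all $v\in H$ and $s\ge1$,
\begin{align}\label{502}
\bP\left(Z_v>10\delta s,\ \ \max_{y\in H}Z_y<Z_v+c_0\gamma_2(H)-10\delta s
\right)\le26e^{-s^2}.
\end{align}
\end{Thm}

Before proving it, we treat a single scale.

\begin{Lem}\label{onescale}
Let $Z$ be a gamma field and let $F$, $m$ and $a$ be as in Lemma \ref{foster}.
Let $v\in K$ satisfy $d(v,y)\le b$ for all $y\in F$. Then, for $s\ge1$,
\begin{align}\label{503}
\bP\left(Z_v>3bs,\ \ \max_{y\in F}Z_y<Z_v+\frac{a\sqrt{\log m}}{20}-5bs\right)
\le13e^{-s^2}.
\end{align}
\end{Lem}

\begin{proof}
Take $q=q^F$ and $N$ as in Definition \ref{field}, and put
$\mu_y=\sqrt{N_y/q_y}$. We have $a\le2b$, and \eqref{302} gives
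$q_y^{-1/2}\le2b$ for all $y\in F$. By Lemma \ref{foster}, the set
\begin{align}
F'=\{y\in F:q_y^{-1/2}\ge a/4\}
\end{align}
has at least $m/2$ points. Let $F''$ consist of the $\lceil m/4\rceil$ points
of $F'$ with the largest values of $\mu_y$, ties being broken by a fixed rule.
The set $F''$ is a function of $N$.

\textbf{Step 1.} Call $y\in F'$ \emph{good} if $|Z_y-Z_v|\le3bs$ and
$|Z_y-\mu_y|\le2bs$. By \eqref{501} and \eqref{207}, each point fails to be
good with probability at most $6e^{-s^2}$. Let $\Omega_1$ be the event that
more than half of the points of $F'$ are good. Markov's inequality gives
$\bP(\Omega_1^c)\le12e^{-s^2}$.

On $\{Z_v>3bs\}$, a good point $y$ has $Z_y>0$, and hence $\mu_y>0$. It also
has $\mu_y\ge Z_v-5bs$. On $\Omega_1$ there are at least $\lceil m/4\rceil$
good points. By the choice of $F''$ and by $(c)$, on
$\Omega_1\cap\{Z_v>3bs\}$ we therefore have
\begin{align}\label{505}
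N_y\ge1\quad\text{and}\quad\mu_y\ge Z_v-5bs\qquad\text{for all }y\in F''.
\end{align}

\textbf{Step 2.} Put $h=\sqrt{(\log m)/22}$, so that
$ah/4\ge a\sqrt{\log m}/20$. Suppose first that $h<s$. Then $ah/4\le bs$, and
every good point satisfies $Z_y\ge Z_v+ah/4-5bs$. So the event in \eqref{503}
is contained in $\Omega_1^c$.

Suppose next that $h\ge s$. Let $\Omega_2$ be the event that $N_y\ge1$ and
$Z_y<\mu_y+hq_y^{-1/2}$ for all $y\in F''$. Conditioning on $N$ and using
$(a)$ and \eqref{208}, we obtain
\begin{align}
\bP(\Omega_2)\le(1-m^{-1/2})^{m/4}\le e^{-\sqrt m/4}\le\frac4{\sqrt m}
=4e^{-11h^2}\le e^{-s^2}.
\end{align}
On $\Omega_1\cap\Omega_2^c\cap\{Z_v>3bs\}$, it follows from \eqref{505} that
some $y\in F''$ satisfies $Z_y\ge\mu_y+ah/4\ge Z_v+ah/4-5bs$. This proves
\eqref{503}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
\textbf{Step 1.} We replace $\gamma_2$ by a recursively defined quantity. For
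$a>0$ and $m\ge2$, call non-empty sets $H_1,\dots,H_m$ an \emph{$a$-split} if
\begin{align}
d(H_i,H_j)\ge a\quad(i\ne j),\qquad\diam H_i\le a/600.
\end{align}
Let $V(H)=0$ if $H$ is a singleton. For larger finite sets, let
\begin{align}\label{508}
V(H)=\max\left\{a\sqrt{\log m}+\min_iV(H_i)\right\},
\end{align}
where the maximum is over all $a>0$ and all $a$-splits made of subsets of $H$.
These subsets are proper, so the recursion is well defined. The maximum is
attained, since for given sets the best $a$ is their least mutual distance.
The function $V$ is non-decreasing, and splits into two singletons show that
$V(H)\ge\sqrt{\log2}\,\diam H$.

For $r=2400$, the sets in $(ii)$ of Theorem \ref{tal} form an $(a/2)$-split.
That theorem thus applies with $c=1/2$, and it gives $\gamma_2(H)\le C'V(H)$
with a universal constant $C'$. So it suffices to prove
\begin{align}\label{509}
\bP\left(Z_v>10\delta s,\ \ \max_HZ<Z_v+\frac{V(H)}{40}-10\delta s\right)
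\le26e^{-s^2}.
\end{align}

\textbf{Step 2.} We prove \eqref{509}, for all $v\in H$ and $s\ge1$, by
induction on $|H|$. For a singleton the event is empty. Otherwise, take an
$a$-split $H_1,\dots,H_m$ which attains \eqref{508}. Choose $y_i\in H_i$, and
put
\begin{align}
\delta_i=\diam H_i,\qquad s'=\sqrt{s^2+\log(2m)}\le s+\sqrt{2\log m}.
\end{align}
Since $\delta_i\le a/600$ and $a\le\delta$, we have
\begin{align}\label{511}
10\delta_is'\le\delta s+\frac{a\sqrt{\log m}}{40}.
\end{align}
We discard the event in \eqref{503} for $F=\{y_1,\dots,y_m\}$ and $b=\delta$.
For each $i$ we also discard the event in \eqref{509} for $H_i$, $y_i$ and
$s'$. The total discarded probability is at most
\begin{align}
13e^{-s^2}+26m\,e^{-s'^2}=26e^{-s^2}.
\end{align}
Suppose that none of these events occurs and that $Z_v>10\delta s$. Then
$Z_{y_i}\ge Z_v+a\sqrt{\log m}/20-5\delta s$ for some $i$. By \eqref{511},
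\begin{align}\label{513}
Z_{y_i}-10\delta_is'\ge Z_v+\frac{a\sqrt{\log m}}{40}-6\delta s>0.
\end{align}
The first condition in the discarded event for $H_i$ therefore holds, so its
second condition fails. Using \eqref{513} again, we conclude that
\begin{align}
\max_HZ\ge Z_{y_i}-10\delta_is'+\frac{V(H_i)}{40}
\ge Z_v+\frac{V(H)}{40}-6\delta s.
\end{align}
This closes the induction.
\end{proof}

\begin{Cor}\label{jump}
Let $Z$ be a gamma field and let $x\in K$. Suppose that $Z_x>0$ a.s.\ and that
$d(x,y)\to0$ as $y\to x$. Then, for any finite sets $F_n$ satisfying
\eqref{205},
\begin{align}
\limsup_{n\to\infty}\,\max_{y\in F_n}Z_y\ge Z_x+c_0\gamma(x)\qquad\text{a.s.}
\end{align}
In particular, if $Z$ has a continuous version, then $\gamma(x)=0$.
\end{Cor}

\begin{proof}
We have $\delta_n=\diam F_n\to0$. Choose $s_n\to\infty$ with
$\delta_ns_n\to0$. By Theorem \ref{lower}, the probabilities of the events
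$\{\max_{F_n}Z\ge Z_x+c_0\gamma_2(F_n)-10\delta_ns_n\}$ tend to one. Hence
a.s.\ infinitely many of them occur.
\end{proof}

\section{Continuity problem for local times}

\begin{Thm}\label{main}
The following are equivalent.

$(i)$ For some $c:K\to(0,\infty)$, the family $\{c(x)L^x_t\}$ has a jointly
continuous version.

$(ii)$ The family $\{L^x_t\}$ has a jointly continuous version.

$(iii)$ $\gamma(x)=0$ for all $x\in K$.

$(iv)$ The Gaussian process $G$ of \eqref{gauss} has a continuous version on
$K$.

\noindent
In this case, the functions $c$ allowed in $(i)$ are exactly the continuous
ones.
\end{Thm}

\begin{proof}
Throughout, $Z_x=\sqrt{L^x_\be}$.

\textbf{Step 1.} We assume $(i)$ and show that $d(x,y)\to0$ and $c(y)\to c(x)$
as $y\to x$. This gives the equivalence of $(i)$ and $(ii)$, and also the last
assertion.

Let $x_n\to x$ in $K$. Under $\bP_x$, a.s.\ we have
$c(x_n)L^{x_n}_t\to c(x)L^x_t>0$ for all $t>0$. Hence $T_{x_n}\to0$ a.s., and
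$\psi(x,x_n)\to1$. Let $\epsilon>0$. Since $L^x_{T_{x_n}}\to0<L^x_\epsilon$,
a.s.\ the path visits $x$ during $(T_{x_n},\epsilon]$ for all large $n$. The
strong Markov property at $T_{x_n}$ yields $\bP_{x_n}(T_x\le\epsilon)\to1$.
Thus $\psi(x_n,x)\to1$, and so $d(x,x_n)\to0$.

By \eqref{501}, $Z_{x_n}\to Z_x$ in $\bP_x$-probability. We also have
$c(x_n)Z_{x_n}^2\to c(x)Z_x^2$ and $Z_x>0$ a.s. Therefore $c(x_n)\to c(x)$.

\textbf{Step 2.} We show that $(ii)$ implies $(iii)$. Under $\bP_x$, the gamma
field $Z$ has a continuous version and $Z_x>0$ a.s. By Step 1, Corollary
\ref{jump} applies, and it gives $\gamma(x)=0$.

\textbf{Step 3.} We show that $(iii)$ implies $(ii)$. Fix a countable dense
set $K_0\subset K$. For each $x\in K$ fix points $y_n(x)\in K_0$ tending to
$x$, and put
\begin{align}
\widetilde L^x_t=\liminf_{n\to\infty}L^{y_n(x)}_t.
\end{align}
Let $z\in E$. By Lemmas \ref{uniform} and \ref{chain}, $\bP_z$-a.s.\ the map
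$K_0\ni y\mapsto Y^y$ extends continuously to $K$, and the extension is a
version of $Y$. The same then holds for
$y\mapsto L^y_{\cdot\wedge\be}=\|Y^y\|Y^y$.

We now apply Fubini's theorem to the variable $\be$. For almost every path
there are arbitrarily large $T$ such that
$K_0\ni y\mapsto L^y_{\cdot\wedge T}$ extends to a map on $K$ which is
continuous for the supremum norm. Hence $\widetilde L$ is a.s.\ jointly
continuous. For each $x$ we have $\widetilde L^x=L^x$ on $[0,\be]$ a.s., and
therefore on $[0,\infty)$ a.s.

\textbf{Step 4.} We show that $(iii)$ and $(iv)$ are equivalent. By
\eqref{gauss}, we have $\bP(|G_x-G_y|>2s\,d(x,y))\le2e^{-s^2}$. So $(iii)$
implies $(iv)$ by Lemma \ref{chain}.

Conversely, assume $(iv)$. Gaussian variables that converge a.s.\ also
converge in $L^2$, so $d(x,y)\to0$ as $y\to x$. Take $F_n$ as in \eqref{205}
and put $M_n=\max_{y\in F_n}(G_y-G_x)$. Then $M_n\to0$ a.s., and the Gaussian
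Poincar\'e inequality gives $\mathrm{Var}(M_n)\le2(\diam F_n)^2\to0$. Hence
$\bE(M_n)\to0$. By $(i)$ of Theorem \ref{tal}, we get $\gamma(x)=0$.
\end{proof}

\begin{Cor}\label{maincor}
Let $\{l^x:x\in K\}$ be local times of $X$ with an arbitrary normalization,
and define $u$ by \eqref{101}. Then $l$ has a jointly continuous version if
and only if the centered Gaussian process with covariance $u(x,y)u(y,x)$ has a
continuous version on $K$.
\end{Cor}

\begin{proof}
Write $l^x=c(x)L^x$. The Gaussian process in question is $c(x)G_x$. If it has
a continuous version, then its variance $c(x)^2$ is continuous. Thus it has a
continuous version exactly when $c$ is continuous and $(iv)$ holds. Now apply
Theorem \ref{main}.
\end{proof}

\section{Continuity problem for permanental processes}

\begin{Thm}\label{permthm}
Let $\alpha>0$. The $\alpha$-permanental process $\Theta$ with kernel $\psi$
has a continuous version on $K$ if and only if $\gamma(x)=0$ for all $x\in K$.
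\end{Thm}

\begin{proof}
The field $\sqrt\Theta$ satisfies \eqref{501}, so sufficiency follows from
Lemma \ref{chain}.

Suppose that $\Theta$ has a continuous version. A sum of $k$ independent
copies of it is continuous and $k\alpha$-permanental, so we may assume
$\alpha\ge1$. Then $\sqrt\Theta$ is a gamma field. Each $\Theta_x$ has the law
of $\Gamma_\alpha$. Hence $\Theta_x>0$ a.s., and the squares $\Theta_x^2$ are
uniformly integrable. By Lemma \ref{permrep},
\begin{align}
2\alpha\,d(x,y)^2=\bE\big((\Theta_x-\Theta_y)^2\big)\to0\qquad\text{as }y\to x.
\end{align}
Corollary \ref{jump} now gives $\gamma(x)=0$.
\end{proof}

The $\alpha$-permanental process with kernel $u(x,y)=\psi(x,y)c(y)$ is
$c(x)\Theta_x$. Its continuity forces that of $c$, since the law of $\Theta_x$
does not depend on $x$. It therefore obeys the criterion of Corollary
\ref{maincor} as well.

\section{Boundedness problem}

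In this section we assume that $d$ is continuous on $K\times K$, and we let
$K_0$ be a countable dense subset of $K$. The number $\gamma(x)$ then measures
the discontinuity at $x$.

\begin{Thm}\label{osc}
Let $x\in K$, and put
\begin{align}
\overline L^{\,x}_t=\lim_{\epsilon\downarrow0}\,
\sup\{L^y_t:y\in(K_0\cup\{x\})\cap B(x,\epsilon)\}.
\end{align}
Then $\bP_x$-a.s., for all $t>0$,
\begin{align}\label{802}
\sqrt{L^x_t}+c_0\gamma(x)\le\sqrt{\overline L^{\,x}_t}
\le\sqrt{L^x_t}+24\gamma(x).
\end{align}
\end{Thm}

\begin{proof}
We first take $t=\be$. Since $d$ is continuous, the sets $F_n$ in \eqref{205}
can be chosen inside $K_0\cup\{x\}$. Corollary \ref{jump} then gives the lower
bound. For the upper bound, use \eqref{501} and apply $(i)$ of Lemma
\ref{chain} with $\lambda=3$ to the sets $(K_0\cup\{x\})\cap B(x,1/k)$. Then
let $y\to x$ and $k\to\infty$.

By Fubini's theorem, a.s.\ \eqref{802} holds for almost every $t>0$. It
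extends to all $t>0$, because $\overline L^{\,x}_t$ is non-decreasing in $t$
and $L^x_t$ is continuous in $t$.
\end{proof}

\begin{Cor}
Suppose in addition that $K$ is compact. If $\gamma(x)<\infty$ for all
$x\in K$, then $\sup_{y\in K_0}L^y_t<\infty$ for all $t$, a.s.\ under every
$\bP_z$. If $\gamma(x)=\infty$ for some $x\in K$, then
$\sup_{y\in K_0}L^y_t=\infty$ for all $t>0$, $\bP_x$-a.s.
\end{Cor}

\begin{proof}
In the first case, $K$ is covered by finitely many balls on which $\gamma_2$
is finite. By \eqref{501}, Lemma \ref{chain} and $d\le1$, we have
$\sup_{y\in K_0}L^y_\be<\infty$ a.s. Fubini's theorem and monotonicity in $t$
give the claim. The second case follows from \eqref{802}.
\end{proof}

\appendix
\section{Continuous versions by chaining}\label{app}

The following lemma is the usual generic chaining bound (see
\cite[Chapter 2]{Tal}). We prove it in the local form used above, which
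requires no compactness.

\begin{Lem}\label{chain}
Let $\{Y^x:x\in K\}$ be random elements of a separable Banach space. Suppose
that, for some $\lambda>0$,
\begin{align}\label{A1}
\bP\big(\|Y^x-Y^y\|>\lambda s\,d(x,y)\big)\le8e^{-s^2},
\qquad x,y\in K,\ s\ge1.
\end{align}

$(i)$ If $U\subset K$ is countable, then a.s.\ there is an $n$ such that
\begin{align}\label{A2}
\|Y^x-Y^y\|\le8\lambda\gamma_2(U)+2\lambda\,2^{n/2}d(x,y)
\qquad\text{for all }x,y\in U.
\end{align}

$(ii)$ Suppose that $\gamma(x)=0$ for all $x\in K$, and let $K_0\subset K$ be
countable and dense. Then a.s.\ the restriction of $Y$ to $K_0$ extends
continuously to $K$, and the extension is a version of $Y$.
\end{Lem}

\begin{proof}
$(i)$ Let $F\subset U$ be finite, and take partitions attaining \eqref{203}.
Choose a point in each cell, and let $\pi_k(x)$ be the point chosen in
$A_k(x)$. Then $\pi_k(x)=x$ for large $k$. The set $\pi_k(F)\cup\pi_{k+1}(F)$
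contains at most $4\cdot2^{2^{k+2}}$ pairs. We apply \eqref{A1} to these pairs
with $s=2\cdot2^{k/2}$, for all $k\ge n$. Outside an event of probability at
most
\begin{align}
\epsilon_n=32\sum_{k\ge n}(2/e)^{2^{k+2}},
\end{align}
we obtain, for all $x,y\in F$,
\begin{align}
\|Y^x-Y^{\pi_n(x)}\|&\le2\lambda\sum_{k\ge n}2^{k/2}\diam A_k(x)
\le2\lambda\gamma_2(U),\\
\|Y^{\pi_n(x)}-Y^{\pi_n(y)}\|&\le4\lambda\gamma_2(U)+2\lambda\,2^{n/2}d(x,y).
\end{align}
So the inequality in \eqref{A2} holds on $F$ with probability at least
$1-\epsilon_n$. Letting $F$ increase to $U$, we see that the same is true on
$U$. Since $\epsilon_n\to0$, the claim follows.

$(ii)$ As $\gamma_2$ dominates the diameter, $d(x,y)\to0$ as $y\to x$. Apply
$(i)$ to $O\cap K_0$ for every $O$ in a countable base of $K$. Each $x\in K$
lies in members of the base with arbitrarily small $\gamma_2$. Hence, outside
a single null set, the oscillation of $Y$ on $K_0\cap B(x,\epsilon)$ tends to
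zero as $\epsilon\downarrow0$, for every $x\in K$. This gives the continuous
extension. It is a version of $Y$, because $Y$ is continuous in probability by
\eqref{A1}.
\end{proof}

\end{document}
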